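\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qab}{{\mathbb Q}^{\rm ab}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\let\al=\alpha
\let\la=\lambda
\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
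\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Regular elements and rigidity]{Overgroups of regular elements\\
 and rational rigidity for $E_7(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finite simple group $E_7(p)$ is a Galois group over $\QQ$
for every prime $p\ge5$. The proof uses a new family of rigid triples, each
containing a long root element and a regular element. The family exists in
types $D_4$, $F_4$, $E_6$ and $E_7$ in every characteristic. It also realises
the groups ${}^3D_4(2^n)$, $F_4(2^{n+1})$, $E_6(2^n)$, ${}^2E_6(2^n)$ and
$E_7(2^n)$, $n\ge1$, over the maximal abelian extension of $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

An element of a simple algebraic group is regular if its centraliser has
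dimension equal to the rank. Such elements lie in few subgroups, and this makes
them good generators for finite groups of Lie type. A principal reason for
wanting such generators is the inverse Galois problem: a generating triple with
product~$1$ which is determined up to conjugacy by its three classes, a
\emph{rigid} triple, gives a Galois realisation over a cyclotomic field, and
over $\QQ$ if the classes are rational. We construct such triples in type
$E_7$ and obtain:

\begin{thmA}   \label{thm:E7}
 For every prime $p\ge5$, the finite simple group $E_7(p)$ is the Galois group
 of a regular extension of $\QQ(\tau)$ with three branch points. In particular
 it is a Galois group over $\QQ$.
\end{thmA}

\noindent
The triple lies in the double cover of $E_7(p)$. It consists of a unipotent
element of type $A_4+A_2$, a root element, and a regular element $\sigma u$,
where $u$ is regular unipotent in a subgroup $A_7$ and $\sigma$ generates the
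centre of that subgroup. The construction does not require good
characteristic, and it also gives:

\begin{thmA}   \label{thm:char2}
 Let $q$ be a power of $2$. The simple groups ${}^3D_4(q)$, $F_4(q)$ (for
 $q>2$), $E_6(q)$, ${}^2E_6(q)$ and $E_7(q)$ are Galois groups of regular
 extensions of $\Qab(\tau)$, and hence are Galois groups over $\Qab$.
\end{thmA}

\noindent
Both results come from Theorem~\ref{thm:pairs}. It says, roughly, that in
types $D_4$, $F_4$, $E_6$ and $E_7$ every semisimple class is attained in
exactly one way as the product of an element of a certain fixed class and a
long root element. In $\SL_n$ this is the familiar property of companion
matrices (see \cite[\S3]{BH}). Our method does not cover $E_8$, the Suzuki
groups or the Ree groups.
\medskip

Positive-dimensional overgroups of regular unipotent elements were studied by
Saxl and Seitz \cite{SS}. Testerman and Zalesski \cite{TZ} showed that the
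connected reductive ones lie in no proper parabolic subgroup. Malle and
Testerman \cite{MT}, whose paper was our starting point, extended this to
disconnected reductive groups whose identity component is not a torus; see
also \cite{BMR}. Guralnick and Malle \cite{GM14} determined the finite Lie
primitive overgroups in exceptional groups in order to prove that $E_8(p)$ is a
Galois group over $\QQ$ for $p\ge7$, a result obtained for large $p$ by Yun
\cite{Yun}. The corresponding statements for $G_2(p)$ and $F_4(p)$, $p\ge5$,
are due to Thompson and Feit--Fong (see \cite[Ch.~II]{MM}) and to Guralnick,
L\"ubeck and Yu \cite{GLY}. Thus $E_7$ is the last exceptional type without a
graph automorphism of its Dynkin diagram. As far as we know, $E_7(p)$ had been
realised over $\QQ$ only for $p$ in certain congruence classes \cite{Ma88,MM}.
The obstacle is the diagonal automorphism, which tends to produce $E_7(p).2$
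instead; the same obstacle for $\PSL_2(p)$ was overcome by Zywina \cite{Zy}.
Over $\Qab$, the classical groups were realised by Belyi \cite{Be} and most
exceptional groups by Malle \cite{Ma88}. To our knowledge the families in
Theorem~\ref{thm:char2} had remained open; see \cite[Ch.~II]{MM}.
\medskip

We use no character theory. Existence and uniqueness of the triples follow from
a comparison of degrees: the invariants of a suitable Levi subgroup on the
minimal nilpotent orbit form a polynomial ring, and its degrees are the
coefficients of the highest coroot. The computation of this ring uses ideas of
Knop \cite{Kn} and Losev \cite{Lo} on invariant moment maps. In types $E_6$
and $E_7$, related configurations of nilpotent orbits occur in Ginzburg's
Rankin--Selberg integrals \cite{Gi} and among the free-field fixtures of
\cite{CDT,CDTZ}. For generation we use results of Liebeck--Seitz \cite{LS94},
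Thompson \cite{Th} and Weigel \cite{We}. Rationality of the regular class in
type $E_7$ comes down to a sign, which we determine by moving the triple in
its family.
\medskip

Section~\ref{sec:prel} fixes notation and constructs pairs without invariants
on the coadjoint module. Theorem~\ref{thm:pairs} is proved in
Section~\ref{sec:prod}. We treat type $E_7$ in Section~\ref{sec:E7} and
characteristic~$2$ in Section~\ref{sec:char2}.

\section{Preliminary results}   \label{sec:prel}

Throughout, $k$ is $\CC$ or $\overline\FF_p$, and $G$ is a simply connected
simple algebraic group of rank $r$ over $k$, obtained from a split group over
$\ZZ$. We write $\fg$ for its Lie algebra, $T$ for the split maximal torus, $W$
for the Weyl group and $\theta$ for the highest root. Simple roots $\al_i$ are
numbered as in Bourbaki, $\varpi_i$ and $\varpi_i^\vee$ are the fundamental
weights and coweights, and $x_i=x_{\al_i}(1)$. The characters of the
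fundamental Weyl modules define $\chi=(\chi_1,\ldots,\chi_r):G\to\bA^r$. This
map induces a bijection on semisimple classes and is smooth at regular elements
\cite{St}. Root elements are always long, and $\cO$ is the closed set
consisting of the root elements and~$1$.

For $G$ as in Table~\ref{tab:L}, let $P=LQ$ be the standard parabolic subgroup
given there, with unipotent radical $Q$. The last column has two meanings. It
lists the integers $a_i=\langle\varpi_i,\theta^\vee\rangle$, and it also lists
the degrees of the Weyl group $W_L$ acting on the Lie algebra of $T$ over $\CC$.
Note further that $\dim\cO=\dim L+r$ and that $W_L$ is a product of symmetric
groups.

\begin{table}[htb]
\caption{The Levi subgroup $L$}   \label{tab:L}
$$\begin{array}{c|ccccc}
 G& \text{nodes of }L& L& \dim L& \dim\cO& \text{degrees}\\
\hline
 D_4& 2& A_1T_3& 6& 10& 1,1,1,2\\
 F_4& 1,2,4& A_2\tilde A_1T_1& 12& 16& 1,2,2,3\\
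 E_6& 1,2,4,6& A_2A_1A_1T_2& 16& 22& 1,1,2,2,2,3\\
 E_7& 1,2,3,5,6,7& A_3A_2A_1T_1& 27& 34& 1,2,2,2,3,3,4
\end{array}$$
\end{table}

In these types $\theta$ is a fundamental weight. So the centraliser of a root
element is the derived group of a parabolic subgroup; it is connected and has
no non-trivial characters.

Call $z\in T$ \emph{admissible} if $M=C_G(z)$ is a Levi subgroup containing
$L$ and $z\in Z(M)^\circ$. We allow $M=G$, that is, $z=1$. Let $\cC_z$ be the
union of the conjugates of $zQ$. It is closed and irreducible of dimension
$\dim G-\dim L$. The variety $\cC_1$ is the closure of the Richardson class of
$P$, and it depends only on the conjugacy class of $L$ \cite{LuS}.

\subsection{Rigidity}
Let $g_1,g_2,g_3$ generate a finite group $H$, with $g_1g_2g_3=1$. We call this
triple \emph{rigid} if every triple with product~$1$ from the same three
$H$-classes is conjugate to it under $H$.

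\begin{lem}   \label{lem:rigid}
 Suppose that $(g_1,g_2,g_3)$ is rigid and that $H/Z(H)$ has trivial centre.
 Let $K\subseteq\Qab$ be a field containing the values of all characters of
 $H$ on the $g_i$. Then $H/Z(H)$ is the Galois group of a regular extension of
 $K(\tau)$, unramified outside $0,1,\infty$, with inertia groups generated by
 the images of the $g_i$.
\end{lem}

\begin{proof}
By the rigidity theorem (\cite[Ch.~I]{MM} or \cite[Ch.~8]{Se}), the $H$-cover
of the line defined by the triple is isomorphic to all its conjugates over $K$.
The same then holds for its quotient by $Z(H)$. This quotient has no
non-trivial automorphisms as an $H/Z(H)$-cover, so it descends to $K$.
\end{proof}

\subsection{Free pairs}
We call $(x,t)\in G^2$ \emph{free} if $x$ and $t$ have no common non-zero fixed
vector in $\fg^*$. This is an open condition. It means that
$(1-\Ad x)\fg+(1-\Ad t)\fg=\fg$, so it implies that multiplication
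$x^G\times t^G\to G$ is dominant. In particular, if $(x,t)$ is free for some
$t\in\cO$, then it is free for general $t\in\cO$, and $t\mapsto\chi(xt)$ is
dominant on $\cO$.

\begin{lem}   \label{lem:step}
 Let $G$ be simply laced. Let $P'=L'Q'$ be the maximal parabolic subgroup for a
 simple root with coefficient $1$ in $\theta$, and put $M=[L',L']$. Let
 $(x_0,t_0)$ be a free pair in $M$ such that $x_0t_0$ has no eigenvalue $1$ on
 $\Lie Q'$. Then each pair $(x,t)\in x_0Q'\times t_0Q'$ is either free or
 $Q'$-conjugate to $(x_0,t_0)$.
\end{lem}

\begin{proof}
Write $\fg^*=\fg^*_{-1}\oplus\fg^*_0\oplus\fg^*_1$, where $\fg_0^*$ is dual to
$\Lie L'$ and $\fg^*_1$ is the annihilator of $\Lie P'$. The element $x_0t_0$
has no fixed vectors on $\fg^*_{\pm1}$. Let $\xi\ne0$ be fixed by $x$ and $t$.
Then $\xi_{-1}=0$, $\xi_0\ne0$, and $\xi_0$ is fixed by $x_0$ and $t_0$. So
$\xi_0$ vanishes on $\Lie M$, and after scaling it is the differential $\omega$
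of the fundamental weight belonging to $P'$.

For each root $\beta$ of $Q'$ we have $\omega([e_\beta,e_{-\beta}])=\pm1$.
Hence the homomorphism $Q'\to\fg_1^*$, $g\mapsto g\omega-\omega$, is bijective.
Thus $\xi$ is $Q'$-conjugate to $\omega$, and the stabiliser of $\omega$ in $P'$
is $L'$. So $(x,t)$ is $Q'$-conjugate to a pair in $L'$, which must be
$(x_0,t_0)$.
\end{proof}

\begin{prop}   \label{prop:free}
 Let $G$ be as in Table~\ref{tab:L} and let $z$ be admissible. Then
 $\cC_z\times\cO$ contains a free pair.
\end{prop}

\begin{proof}
We begin in $\SL_n$, $n\ge3$. Let $x$ be the unipotent companion matrix and $s$
a semisimple companion matrix without eigenvalue~$1$. Then $t=x^{-1}s$ is a
transvection and $\langle x,t\rangle$ is irreducible. Suppose a matrix $A$ is
fixed by this group modulo scalars. It commutes with $s$, since $s$ is
semisimple. The scalar matrix $tAt^{-1}-A$ has rank at most~$2$, so it is zero.
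Hence $A$ is scalar, and $(x,t)$ is free.

We now apply Lemma~\ref{lem:step} repeatedly. Each time we take $t_0$ to be a
general root element of $M$, so that the eigenvalue condition holds by
dominance.

For $G=D_4$ take $M=A_3$, with $x_0$ regular unipotent in the standard Borel
subgroup of $M$. Two roots of $Q'$ have the same height, so $[x_0,Q']$ has
codimension at least~$2$ in $Q'$. Choose $g\notin[x_0,Q']$ in the product of
the non-simple root subgroups of $Q'$. Then $(x_0g,t_0)$ is free. Also $x_0g$
lies in the unipotent radical of a minimal parabolic subgroup, so in $\cC_1$.

For $G=F_4$ take the pair just found in the long root subgroup $D_4$. We may
assume that its product has no eigenvalue~$1$ on $\fg/\Lie D_4$, and then the
pair is free in $G$. The unipotent radical of the parabolic subgroup with nodes
$1,3,4$ meets $D_4$ in the unipotent radical of a minimal parabolic subgroup.
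Its Richardson class is that of $P$, because $G$ has only one unipotent class
of dimension~$40$ \cite[Tab.~22.1.4]{LS12}. So the pair lies in
$\cC_1\times\cO$.

Next consider the standard chain $A_4<D_5<E_6<E_7$, on the first $4,5,6,7$
nodes of $E_7$. For $G=D_5$ take $M=A_4$ and $x_0=x_1x_2x_3x_4$. Here
$Q'\cong\Lambda^2k^5$. On this module $t_0$ has a $7$-dimensional fixed space.
The fixed space of $x_0$ has dimension at most~$2$, since an invariant
alternating form on $k^5$ is determined by its values on $(v,x_0v)$ and
$(v,x_0^2v)$ for a cyclic vector $v$. So there is
$g\in Q'\setminus C_{Q'}(x_0)C_{Q'}(t_0)$, and $(x_0,gt_0g^{-1})$ is free.
To pass to $E_6$ we multiply the first element by $x_6$, and to pass to $E_7$
we multiply it by $x_7$. Each multiplication lowers the rank of its
centraliser, because regular unipotent elements of a Levi subgroup are
distinguished in it. So the lemma gives free pairs $(x,t)$ in $E_6$ and $E_7$
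with
$$x=\prod_{i\ne5}x_i.$$

To see that $x\in\cC_1$, let $\nu$ be the coweight with value $-4$ on $\al_5$
and value $1$ on the other simple roots. Then $x$ lies in the unipotent radical
of the parabolic subgroup defined by $\nu$. The value of $\nu$ on a root is
congruent to its height modulo~$5$. The roots of height~$5$ in $E_7$ are
$$1011110,\quad0101111,\quad0112100;\qquad0011111,\quad1111100;\qquad0111110.$$
They are killed by $\nu$, and they form a base, of type $A_3A_2A_1$, of the
system of roots of height divisible by~$5$. The four that lie in $E_6$ form a
base of type $A_2A_1A_1$. So in both types $C_G(\nu)$ is conjugate to $L$, and
$x\in\cC_1$. This settles the case $z=1$.

In general put $M=C_G(z)$. By openness there is a free pair $(z'u,t)$ with
$z'\in Z(M)^\circ$, $C_G(z')=M$, $u\in Q$ and $t\in\cO$. After conjugating by
$Q$ we may assume $u\in Q\cap M$. Then $zu$ and $z'u$ have the same fixed space
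on $\fg^*$, so $(zu,t)$ is free.
\end{proof}

\section{Products with a root element}   \label{sec:prod}

In this section $G$ and $L$ are as in Table~\ref{tab:L}.

\subsection{Invariants on the minimal orbit}
Let $k=\CC$ and identify $\fg$ with $\fg^*$ by the Killing form
$\kappa$. Let $\cE$ be the closure of the minimal nilpotent orbit, so that
$\exp:\cE\to\cO$ is an isomorphism. The variety $\cE$ is normal, and
$\cE\setminus\{0\}$ is symplectic. The stabiliser of a non-zero point is
connected and has no characters. Hence $\cE\setminus\{0\}$ is simply connected
and $\CC[\cE]$ is factorial. Let $\mu:\cE\to\fl=\Lie L$ be the orthogonal
projection; this is the moment map for $L$.

\begin{prop}   \label{prop:inv}
 The map $\mu$ induces an isomorphism of graded algebras
 $\CC[\fl]^L\cong\CC[\cE]^L$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:free} with $C_G(z)=L$, so that $\cC_z$ is the class
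of $z$. It shows that general points of $\cE$ have finite stabiliser in $L$.
Thus $\mu$ is dominant, and $A=\CC[\fl]^L=\CC[\ft]^{W_L}$ embeds into the
normal domain $R=\CC[\cE]^L$, where $\ft=\Lie T$. As $\dim\cE-\dim L=r$, the
ring $R$ is algebraic over $A$. Let $\pi:\cE\to\Spec R$ be the quotient map.
The Hamiltonian vector field of a function $f$ is $\xi_f(e)=[\nabla f(e),e]$,
where the gradient is that of any extension of $f$ to $\fg$.
\smallskip

\noindent{\bf Step 1:} \emph{$R$ is finite over $A$.}
By the graded Nakayama lemma, it suffices to show that $f(e)=0$ whenever
$f\in R$ is homogeneous of degree $d>0$, the point $e\ne0$ has closed
$L$-orbit, and $\mu(e)$ is nilpotent.

The field $\xi_f$ kills $\mu$, hence $A$, hence $R$. So its local flow
preserves the fibres of $\pi$. The flow commutes with $\fl$, so it preserves
orbit dimensions. The closed orbit is the only orbit of minimal dimension in
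its fibre, and therefore $\xi_f(e)=[a,e]$ for some $a\in\fl$. Since $\xi_f$
kills $\mu$, we have $[a,\mu(e)]=0$. A nilpotent element is orthogonal to its
centraliser. Applying this to $e$ and to $\mu(e)$ gives
$$d\,f(e)=\kappa(\nabla f(e),e)=\kappa(a,e)=\kappa(a,\mu(e))=0.$$

\noindent{\bf Step 2:} \emph{$R=\CC[\ft]^{W'}$ for a subgroup $W'\le W_L$.}
Let $b\in A$ be irreducible. Let $D\subset\cE$ be a prime divisor dominating
the divisor $b=0$ of $\Spec A$, and let $m$ be the order of $b$ along $D$.
Extend the valuation $v$ of $D$ to an algebraic closure of $\CC(\cE)$, and let
$e$ be the generic point of $\cE$. Writing $b$ locally as a unit times the
$m$th power of an equation of $D$, we see that the derivation $\xi_b$ raises
$v$ by at least $m-1$. As $\xi_b$ kills $\mu$, we have
$$\xi_b^n(e)=\big(\ad\nabla b(\mu(e))\big)^n\,e\qquad(n\ge0).$$

Conjugate $e$ by an element of $L$ over the algebraic closure so that
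$\eta=\mu(e)$ lies in $\ft$. This changes valuations by a bounded amount.
Letting $n$ grow, we get $v(\al(\nabla b(\eta)))\ge m-1$ for each root $\al$
occurring in $e$. These roots span $\ft^*$, since $e$ has finite stabiliser.
So $v(\nabla b(\eta))\ge m-1$.

The point $\eta$ is integral for $v$, and it reduces to the generic point of a
component of the divisor $b=0$ in $\ft$. If this component is not a reflecting
hyperplane of $W_L$, then $b$ has a simple zero along it, so
$v(\nabla b(\eta))=0$ and $m=1$. Otherwise $b$ has a double zero along it, so
$v(\nabla b(\eta))=m/2$ and $m\le2$.

As $\pi$ is surjective, each prime divisor of $\Spec R$ is dominated by some
such $D$. Hence $\Spec R\to\ft/W_L$ is ramified only over the discriminant,
with index at most~$2$. By Abhyankar's lemma and purity of the branch locus,
its normalised pull-back to $\ft$ is \'etale, and so is a trivial cover. This
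proves the claim. The two gradings of $R$ agree, since their Euler derivations
agree on $A$.
\smallskip

\noindent{\bf Step 3:} \emph{$W'$ is generated by reflections.}
We first show that $\pi$ maps no prime divisor $D$ into a subset of
codimension~$2$. Such a divisor would be $L$-stable, and so defined by a
semi-invariant $g$. Let $\iota$ be a Chevalley involution inverting $T$. Then
$g\,\iota(g)\in R$. Its zero set in $\Spec R$ has pure codimension~$1$ and is
the union of $\pi(D)$ and $\iota\pi(D)$. So $\pi(D)$ has codimension~$1$.

Let $W''$ be generated by the reflections in $W'$. The map
$\ft/W''\to\Spec R$ is \'etale outside codimension~$2$. Its pull-back to $\cE$
is then \'etale over the complement of a closed set of codimension at
least~$2$ in $\cE\setminus\{0\}$. This complement is simply connected. So
$\CC[\ft]^{W''}$ embeds into $\CC[\cE]$ over $R$. As $L$ is connected, it fixes
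all elements algebraic over $R$. Thus $W''=W'$.
\smallskip

Finally, the degree one part of $R$ is dual to the centre of $\fl$. So the
reflection groups $W'$ and $W_L$ have the same rank. Since $W_L$ is a product
of symmetric groups, $W'=W_L$.
\end{proof}

\subsection{Existence and uniqueness}
Now let $k$ be $\CC$ or $\overline\FF_p$, and put $f_i(x,t)=\chi_i(xt)$.

\begin{thm}   \label{thm:pairs}
 Let $G$ be of type $D_4$, $F_4$, $E_6$ or $E_7$, and let $z$ be admissible.
 For every $s\in G$ there is exactly one closed $G$-orbit of pairs
 $(x,t)\in\cC_z\times\cO$ with $\chi(xt)=\chi(s)$. If $k=\CC$, then
 $\CC[\cC_z\times\cO]^G$ is the polynomial ring $\CC[f_1,\ldots,f_r]$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:free}, the $f_i$ are algebraically independent on
$\cC_z\times\cO$.

First let $k=\CC$ and $C_G(z)=L$. Then $\cC_z\cong G/L$, and the ring of
invariants is $R=\CC[\cE]^L$. For $e\in\cE$ we have $e^{a_i+1}=0$ on the $i$th
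fundamental module. So $f_i=\chi_i(z\exp e)$ has degree at most $a_i$ in $e$.
The monomials $\prod f_i^{n_i}$ with $\sum a_in_i\le d$ are therefore linearly
independent elements of $R$ of degree at most $d$. By
Proposition~\ref{prop:inv} and Table~\ref{tab:L}, their number is the dimension
of the space of all such elements. Hence $R=\CC[f_1,\ldots,f_r]$.

In general let $\Lambda$ be $\CC[[\varepsilon]]$ if $k=\CC$, and the ring of
Witt vectors of $k$ otherwise. Its field of fractions embeds into $\CC$. Lift
$z$ to $\tilde z\in Z(L)^\circ(\Lambda)$ so that its centraliser in the generic
fibre is $L$. Consider the $\Lambda$-morphism
$$\phi:Q\times G\to G\times G,\qquad
  (u,g)\mapsto(\tilde zu,\,gx_\theta(1)g^{-1}).$$
Let $B=\Lambda[G\times G]^G$. By the first case, $\phi^*b$ is a polynomial in
the $\phi^*f_i$ over the field of fractions, for every $b\in B$. Its
coefficients lie in $\Lambda$, since otherwise clearing denominators would give
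a relation among the $f_i$ over $k$. So the restriction of each $b\in B$ to
$\cC_z\times\cO$ is a polynomial in the $f_i$. If $k=\CC$, all invariants are
such restrictions, and the last assertion follows.

By \cite[Thm.~3]{Ses}, the $k$-points of $\Spec B$ correspond to the closed
orbits in $G\times G$ over $k$, and closed $G$-stable sets have closed image in
$\Spec B$. We have just shown that $(f_1,\ldots,f_r)$ is a closed embedding of
the image of $\cC_z\times\cO$ into $\bA^r$. It is also dominant, so it is
bijective.
\end{proof}

\begin{rem}   \label{rem:unique}
If the closed orbit in Theorem~\ref{thm:pairs} has finite stabiliser, it cannot
lie in the closure of another orbit. It then consists of \emph{all} pairs in
$\cC_z\times\cO$ with $\chi(xt)=\chi(s)$.
\end{rem}

\section{The case of $E_7$}   \label{sec:E7}

In this section $G$ has type $E_7$, the characteristic of $k$ is $0$ or
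$p\ge5$, and $\cC=\cC_1$. The dense class in $\cC$ is $A_4+A_2$, of
dimension~$106$, with representative $\prod_{i\ne5}x_i$. In the adjoint group
its centraliser is connected with reductive part $A_1$
\cite[Tab.~22.1.2]{LS12}. The same holds in $G$, because $Z(G)=\{\pm1\}$ lies
in the central torus of the Levi subgroup $A_4A_2T_1$.

Let $V$ be the $56$-dimensional symplectic module. Under $\varpi_4^\vee$ it is
the sum of weight spaces $V(i)$, $-3\le i\le3$, of dimensions
$4,6,12,12,12,6,4$. As modules for $[L,L]=\SL_4\times\SL_3\times\SL_2$, and up
to duals,
$$V(0)\cong\Lambda^2k^4\otimes k^2,\qquad V(1)\cong k^4\otimes k^3.$$
Root elements $t$ are the only non-trivial unipotent elements for which $t-1$
has rank at most~$12$ on $V$. They satisfy $(t-1)^2=0$, the root subgroup $U_t$
through $t$ acts as $1+k(t-1)$, and $V/V^t$ is the natural module for the Levi
factor $D_6$ of $C_G(t)$. The subsystem subgroup $A_7=\SL_8/\{\pm1\}$ acts on
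$V$ as $\Lambda^2k^8\oplus\Lambda^6k^8$.

\subsection{Overgroups}

\begin{lem}   \label{lem:irr}
 Let $(x,t)\in\cC\times\cO$ be such that $xt$ has no eigenvalue $1$ on $V$.
 Then $t\ne1$, $\dim V^x=12$, and $H=\langle x,t\rangle$ lies in no proper
 parabolic subgroup of $G$.
\end{lem}

\begin{proof}
For $x\in Q$, the map $x-1$ sends $\bigoplus_{j\ge i}V(j)$ into
$\bigoplus_{j>i}V(j)$. So $\dim V^x\ge\dim V(i)$ for all $i$. As
$V^x\cap V^t=0$ and $\dim V^t\ge44$, we get $t\ne1$, $\dim V^x=12$ and
$V=V^x\oplus V^t$.

Let $\gamma$ be a cocharacter centralising $H$. It has a fixed point on the
projective variety of conjugates of $Q$ containing $x$. So we may assume that
$x\in Q$ and that $\gamma$ is a cocharacter of $T$. The inequality above holds
in each weight space of $\gamma$, and for $i=0,1$ it must be an equality in
each. Hence, as modules for $\gamma$,
$$V(0)\cong V(1)\cong V^x\cong V/V^t.$$
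The weights of $\gamma$ on $V(0)$, and so on $V(1)$, have sum zero. Thus
$\gamma$ lies in $[L,L]$. Let $a,b,c$ be the squared lengths of its components
in $\SL_4,\SL_3,\SL_2$, where coroots have squared length~$2$. The sums of the
squares of the weights of $\gamma$ on $V(0)$, $V(1)$ and $V/V^t$ are
$$4a+6c,\qquad 3a+4b,\qquad 2(a+b+c).$$
They are equal. Comparing the sum of the first two with twice the third gives
$3a+2c=0$. So $a=c=0$, then $b=0$, and $\gamma$ is trivial.

Suppose $H$ lies in a proper parabolic subgroup. The projection of $(x,t)$ to a
Levi factor is a limit of conjugates, so it satisfies the same hypotheses. It
is centralised by a non-trivial cocharacter, a contradiction.
\end{proof}

We use the following result of Liebeck and Seitz \cite[Thm.~2.1]{LS94}: in
characteristic different from~$2$, a simple closed connected subgroup of $G$
generated by root subgroups is either a simple subsystem subgroup, or the
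connected fixed point group of a graph automorphism of one. As in \cite{MT},
some care is needed because $x$ may lie outside the identity component of an
overgroup.

\begin{prop}   \label{prop:dense}
 In the situation of Lemma~\ref{lem:irr}, the $H$-conjugates of $U_t$ generate
 $G$. Moreover $C_G(H)=Z(G)$, the element $x$ lies in the class $A_4+A_2$, and
 $xt$ is regular.
\end{prop}

\begin{proof}
Let $X$ be the closed connected subgroup generated by these conjugates. It is
normalised by $H$, so it is semisimple by Lemma~\ref{lem:irr} and the
Borel--Tits theorem. The image of $(\Ad t-1)^2$ on $\fg$ is the line
$\Lie U_t$. No non-trivial unipotent element of a simple factor of $X$ acts
quadratically on the Lie algebra of that factor. So $\Lie U_t$ lies in the Lie
algebra of every factor in which $U_t$ has non-trivial projection. There can be
only one such factor. Hence the factors are generated by root subgroups and are
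permuted transitively by $x$. So $X$ is simple, or of type $A_1^p$ with
$p\in\{5,7\}$. In all cases $X$ lies in a subsystem subgroup $Y$ that is simple
or equal to $X$.

Suppose $Y$ has rank less than~$7$. Then $C=C_G(X)^\circ$ is non-trivial, and
it is normalised by $x$. If $C$ is not a torus, then $x$ normalises a Borel
subgroup of $C$ and so centralises a non-trivial unipotent element of $C$. So
does $H$, contradicting Lemma~\ref{lem:irr} by Borel--Tits. If $C$ is a torus,
then $x$ fixes no non-trivial cocharacter of it, which forces $p>0$ and
$\dim C\ge p-1\ge4$. Then $X$ lies in a Levi subgroup of semisimple rank at
most~$3$. Every subsystem of $E_7$ of rank at most~$3$ is orthogonal to a root,
so $C$ is not a torus after all.

Thus $Y$ is $A_1^7$, $A_7$ or $G$. In the first case $x$ permutes the seven
$8$-dimensional summands of $V$ transitively, so $\dim V^x\le8$, which is
false. In the second case $t$ is a transvection, and $X$ is the image of
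$\Sp_8$ or $\SL_8$. For $\Sp_8$ we would have $V^X\ne0$ and so $V^H\ne0$. For
$\SL_8$ we have $x\in X$, as $|N_G(X):X|=2$, and $H$ is irreducible on $k^8$ by
Lemma~\ref{lem:irr}. Then $x$ has a single Jordan block on $k^8$, and
$\dim V^x=4+4$, which is again false. So $X=G$.

An element centralising $t$ centralises $U_t$, whence $C_G(H)=Z(G)$. On $\fg$
and on $V$, the elements of $U_t$ act as polynomials in $t$. So the
$H$-conjugates of $t$ generate a group that is irreducible on both modules.
Scott's inequality \cite{Sc} for $\fg$ now gives
$$\dim x^G+\dim t^G+\dim(xt)^G\ge2\cdot133=106+34+126.$$
The three terms on the left are at most $106$, $34$ and $126$, so equality
holds in each.
\end{proof}

Write $G(p)$ for $G(\FF_p)$, so that $E_7(p)=G(p)/\{\pm1\}$.

\begin{cor}   \label{cor:gen}
 If moreover $k=\overline\FF_p$ and $x,t\in G(p)$, then $H=G(p)$.
\end{cor}

\begin{proof}
Let $K$ be generated by the $H$-conjugates of $t$. It is irreducible on $V$ and
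on $\fg$, and it is generated by elements acting quadratically on $V$. As
$p\ge5$, Thompson's classification of quadratic pairs (\cite{Th}; see also
\cite{Ch}) shows that $K$ is a central product of quasi-simple groups of Lie
type in characteristic $p$. A quadratic element lies in a single factor, and
the root subgroups through elements of different factors commute. So there is
only one factor, by Proposition~\ref{prop:dense}.

Thus $K$ is the image of a finite group of Lie type inside a simply connected
simple algebraic group $Y$. By \cite{PS}, we may extend $V$ to a restricted
irreducible $Y$-module whose weights take only the values $0,\pm1$ on the
coroots of long roots. Let $g\in K$ be the image of a long root element of $Y$.
It lies in the closure of the $Y$-class of $t$, so $g-1$ has rank at most~$12$,
and $g$ is a root element of $G$. The root subgroup of $Y$ through $g$ acts as
$1+k(g-1)=U_g$. Its $K$-conjugates generate the image of $Y$, which therefore
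lies in $G$. The Lie algebra of this image is $K$-stable, so equals $\fg$.
Hence $Y$ has type $E_7$, and $K=G(p)$ by comparing orders.
\end{proof}

\subsection{Inverting a pair}
Here we work in characteristic~$0$, with varieties defined over $\QQ$. Let
$\sigma_0\in A_7$ be the image of the scalar matrix $\zeta_8\in\SL_8$. It has
order~$4$, centraliser $A_7$, and eigenvalues $\pm i$ on $V$. As $-1\in W$, it
is conjugate to its inverse, so $\chi(\sigma_0)\in\ZZ^7$. Our aim is the
following result.

\begin{prop}   \label{prop:invert}
 Let $K$ be a field of characteristic $0$, and let $(x,t)$ be a $K$-point of
 $\cC\times\cO$ with $\chi(xt)=\chi(\sigma_0)$. Then some $c\in G(K)$ inverts
 both $x$ and $t$.
\end{prop}

The point is that $c$ can be found in the simply connected group. Let $\cN$ be
the closure of the nilpotent orbit $A_4+A_2$. We identify $\cC\times\cO$ with
$\cY=\cN\times\cE$ by $(x,t)=(\exp y,\exp e)$. Scaling $y$ and $e$ makes
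$R=\QQ[\cY]^G=\QQ[f_1,\ldots,f_7]$ a bigraded ring. Let $I_d$, for
$d=2,6,8,10,12,14,18$, be basic invariants of $\fg$.

Let $\Omega$ be the set of weights of $\Lambda^2k^8$. Its $28$ elements have
sum zero, and $\Omega\cup-\Omega$ is the set of weights of $V$. Put
$$\Delta=\prod_{\la\in\Omega}(e^\la-1)=\prod_{\la\in\Omega}
  (e^{\la/2}-e^{-\la/2}),\qquad \Delta_0=\prod_{\la\in\Omega}\la.$$
Both are $W$-invariant up to sign and are fixed by the reflections of $A_7$. So
they are $W$-invariant, and we regard them as invariant functions on $G$ and
$\fg$. Their squares are $\det(g-1)$ and $\det$ on $V$. The class function
$\Delta$ is irreducible, since its divisor on $T$ is a sum of $28$ distinct
subtori permuted transitively by $W$. We have
\begin{equation}   \label{eq:value}
 \Delta(\sigma_0)=(i-1)^{28}=-2^{14}.
\end{equation}

\begin{lem}   \label{lem:additive}
 \begin{enumerate}[\rm(a)]
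  \item $R$ is the polynomial ring in the functions $I_d(y+e)$.
  \item On $\cY$ we have $\Delta(xt)=\Delta_0(y+e)$, and this function has
   bidegree $(22,6)$.
 \end{enumerate}
\end{lem}

\begin{proof}
(a) The sum map $\cY\to\fg$ is dominant by Proposition~\ref{prop:free}. So the
$I_d(y+e)$ are algebraically independent. Let $b=y+e+\cdots$ be the
Campbell--Hausdorff series. In the completion of $R$ for the total degree, each
$f_i=\chi_i(\exp b)$ is a power series in the $I_d(b)$. Hence so is each
homogeneous element of $R$. Comparing lowest terms shows that it is a
polynomial in the $I_d(y+e)$.

(b) On $V$, the maps $y$ and $e$ have ranks at most $44$ and $12$. So
$\det(y+e)$ is a bilinear function of $\Lambda^{44}y$ and $\Lambda^{12}e$, and
has bidegree $(44,12)$. Also $\det(xt-1)=\det(t-x^{-1})=\det(hy+e)$, where $h$
is a unipotent polynomial in $y$. As $\Lambda^{44}(hy)=\Lambda^{44}y$, we get
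$\Delta(xt)^2=\Delta_0(y+e)^2$. The lowest term of $\Delta(\exp b)$ is
$\Delta_0(y+e)$, which fixes the sign.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invert}]
Write $\Delta\in R$ for the function in Lemma~\ref{lem:additive}(b). Let
$\cY^\circ$ be the affine open set where $\Delta\ne0$, and put
$\cU=\Spec R[\Delta^{-1}]$. By Proposition~\ref{prop:dense}, the adjoint group
$G_{\rm ad}$ acts on $\cY^\circ$ with trivial stabilisers. So
$\cY^\circ\to\cU$ is a $G_{\rm ad}$-torsor, by Luna's slice theorem.

All $I_d$ have even degree. So for each $(y,e)\in\cY^\circ$, a unique element
of $G_{\rm ad}$ sends $(y,e)$ to $(-y,-e)$. Its two lifts $\pm c\in G$ form a
$G_{\rm ad}$-equivariant \'etale double cover of $\cY^\circ$, which descends to
a double cover $\tilde\cU\to\cU$ over $\QQ$. It suffices to show that the
fibre of $\tilde\cU$ over the rational point $\chi(\sigma_0)$ consists of two
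rational points. As $R$ is a polynomial ring and $\Delta$ is irreducible, the
cover has an equation
$$w^2=a\Delta^m,\qquad a\in\QQ^\times,\quad m\in\{0,1\}.$$

For $(y,e)\in\cY^\circ$, the element $y$ lies in the orbit $A_4+A_2$. It has
Jordan blocks $7^4,5^2,3^6$ on $V$. Thus
$$N=(\ker y\cap y^4V)/(\ker y\cap y^5V)$$
has dimension~$2$. It carries the symplectic form
$(y^4v,y^4v')\mapsto(y^4v,v')$, and $c$ acts on it as an element of $\SL(N)$.
Now $c^2$ centralises $y$ and $e$, so $c^2=\pm1$, and the sign is constant on
$\cY^\circ$. If $c^2=1$, then $c$ acts on $N$ as $\pm1$. Choosing the lift that
acts trivially then splits the cover over $\QQ$, and we are done. So assume
$c^2=-1$.
\smallskip

\noindent{\bf Step 1:} \emph{$m=1$.}
Otherwise, over $\CC$ we can choose $c$ as an equivariant morphism
$\cY^\circ\to G$. Fix $y$ in the dense orbit of $\cN$. Taking the
$i$-eigenline on $N$ of $c(y,\Ad(g)e_\theta)$ defines a rational map from $G$ to
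$\mathbb P(N)$. It is equivariant for left translation by $C_G(y)$ and
invariant under right translation by $C_G(e_\theta)$. The ring $\CC[G]$ is
factorial with constant units. So the map lifts to a morphism $\psi:G\to N$
with coprime coordinates, unique up to a scalar. Neither centraliser has a
non-trivial character. Hence $\psi(hgh')=h\psi(g)$ for $h\in C_G(y)$ and
$h'\in C_G(e_\theta)$. Taking $h=h'=-1$ gives $\psi=-\psi$, a contradiction.
\smallskip

\noindent{\bf Step 2:} \emph{$-a$ is a square.}
Let $\zeta$ be a primitive $7$th root of unity and
$\eta=\operatorname{diag}(1,\zeta,\ldots,\zeta^6,0)\in\Lie A_7$. The class of
$\eta$ is stable under the Galois group. So by Lemma~\ref{lem:additive}(a) the
values $I_d(\eta)$ define a rational point $P_0$ of $\Spec R$. Multiplication by
$2$ is an even permutation of $\ZZ/7\ZZ$, so
$$\Delta(P_0)=\prod_j\zeta^j\prod_{j<l}
  \frac{\zeta^{2j}-\zeta^{2l}}{\zeta^j-\zeta^l}=1.$$

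The element $\eta$ is conjugate to $\zeta\eta$ and to $-\eta$. So $P_0$ is fixed
by the $14$th roots of unity acting diagonally on $(y,e)$. Their fixed locus in
$\Spec R$ is the line with coordinate $I_{14}$. The torus $\Gm^2$ preserves
this line, so a one-dimensional subtorus fixes $P_0$. As $\Delta(P_0)\ne0$ and
$\Delta$ has bidegree $(22,6)$, this subtorus is $\{(v^3,v^{-11})\}$.

Therefore, for each geometric point $(y,e)$ over $P_0$, there is a unique
cocharacter $\gamma$ of $G_{\rm ad}$ with
$\gamma(v)(y,e)=(v^3y,v^{-11}e)$. Let $\tilde\gamma$ be the lift of $2\gamma$ to
$G$. Both $\tilde\gamma(i)$ and $\tilde\gamma(-i)$ send $(y,e)$ to $(-y,-e)$.
They are distinct, because $\tilde\gamma(-1)=c^2=-1$. The assignment
$(y,e)\mapsto\tilde\gamma$ commutes with conjugation and with the Galois group.
So the Galois group acts on the fibre of $\tilde\cU$ over $P_0$ as it does on
$\{\pm i\}$. This fibre is $w^2=a$, which proves the claim.
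\smallskip

The cover is thus $w^2=-\Delta$. By \eqref{eq:value}, its fibre over
$\chi(\sigma_0)$ is $w^2=2^{14}$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E7}}
Let $k=\overline\FF_p$ with $p\ge5$, and let $F$ be the Frobenius map with fixed
points $G(p)$. By Lemma~\ref{lem:rigid} and Hilbert's irreducibility theorem,
it suffices to prove the following.

\begin{thm}
 There are $x,t\in G(p)$ with $(x,t)\in\cC\times\cO$ and
 $\chi(xt)=\chi(\sigma_0)$. For any such pair, $(x,t,(xt)^{-1})$ is a rigid
 generating triple of $G(p)$ whose three classes are rational.
\end{thm}

\begin{proof}
The closed orbit over $\chi(\sigma_0)$ given by Theorem~\ref{thm:pairs} is
$F$-stable, by uniqueness. By Lang's theorem it contains an $F$-fixed pair. Let
$(x,t)$ be any pair as in the statement. It generates $G(p)$ by
Corollary~\ref{cor:gen}. By Proposition~\ref{prop:dense}, $x$ has type $A_4+A_2$
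and $s=xt$ is regular. So $s=\sigma u$, where $\sigma\in G(p)$ is conjugate to
$\sigma_0$ and $u$ is regular unipotent in $M=C_G(\sigma)\cong\SL_8/\{\pm1\}$.
Let $U$ be the unique maximal unipotent subgroup of $M$ containing $u$. Then
$$C_G(s)=\langle\sigma\rangle\times C_U(u),$$
and $C_U(u)$ is connected.
\smallskip

\noindent{\bf Rigidity.}
Let $x',t'\in G(p)$ be conjugates of $x,t$ with $x't'=s$. By
Remark~\ref{rem:unique}, some $g\in G$ conjugates $(x,t)$ to $(x',t')$. Then
$g^{-1}F(g)$ centralises $x$ and $t$, so it is $\pm1$. But $g\in C_G(s)$ and $F$
fixes $\sigma$, so $g^{-1}F(g)$ is unipotent. Hence $g\in G(p)$.
\smallskip

\noindent{\bf Rationality.}
For $j$ prime to $p$, the elements $x^j$ and $t^j$ are conjugate in $G$ to $x$
and $t$. The centralisers are connected, so they are conjugate to $x$ and $t$
in $G(p)$.

If also $j\equiv1\pmod4$, then $s^j=\sigma u^j$. Choose an $F$-stable maximal
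torus of $M$ normalising $U$. As $M\cong\SL_8/\{\pm1\}$, half the sum of the
positive coroots is a cocharacter $\rho^\vee$ of this torus, and it commutes
with $F$. The element $\rho^\vee(j)\in M^F$ conjugates $u$ into $u^j[U,U]$.
This coset is a single $U$-class with connected centralisers. So $u$ and $u^j$
are conjugate in $M^F$, and $s$ and $s^j$ are conjugate in $G(p)$.

It remains to show that $s$ is conjugate to $s^{-1}$ in $G(p)$. After
conjugating in $G(p)$ we may assume $x=\prod_{i\ne5}x_i$. Let
$\tilde x\in G(\ZZ_p)$ be given by the same product. Write
$t=g_0x_\theta(1)g_0^{-1}$ with $g_0\in G(p)$, and consider the
$\ZZ_p$-morphism
$$G\to\bA^7,\qquad g\mapsto\chi(\tilde x\,gx_\theta(1)g^{-1}).$$
Since $\langle s,t\rangle$ is irreducible on $\fg$, the tangent spaces at $s$
of $x\cO$ and of $s^G$ span that of $G$. The map $\chi$ is constant on $s^G$
and smooth at the regular element $s$. So our morphism is smooth at $g_0$. By
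Hensel's lemma, $t$ lifts to a root element $\tilde t\in G(\ZZ_p)$ with
$\chi(\tilde x\tilde t)=\chi(\sigma_0)\in\ZZ^7$.

By Proposition~\ref{prop:invert}, some $c\in G(\QQ_p)$ inverts $\tilde x$ and
$\tilde t$. The group $\langle\tilde x,\tilde t\rangle$ is irreducible on $V$
modulo $p$. So the standard $\ZZ_p$-lattice in $V$ is its only stable lattice up
to scalars. As $c$ normalises this group and $\det c=1$, it preserves the
lattice, that is, $c\in G(\ZZ_p)$. Its reduction lies in $G(p)$ and conjugates
$s$ to $x^{-1}t^{-1}=x^{-1}s^{-1}x$.
\end{proof}

\section{Exceptional types in characteristic $2$}   \label{sec:char2}

Let $k=\overline\FF_2$ and let $S$ be one of the groups in
Theorem~\ref{thm:char2}. Write $S=G^F/Z(G^F)$ for the standard split or twisted
Frobenius map $F$. We use $E_6^\eps(q)$ for $E_6(q)$ when $\eps=1$ and for
${}^2E_6(q)$ when $\eps=-1$. Put $d=\gcd(3,q-\eps)$ in type $E_6$, and $d=1$
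otherwise. Then $S$ has index $d$ in $G_{\rm ad}^F$.

The group $G_{\rm ad}^F$ has a cyclic maximal torus $T_0$ of the order shown in
Table~\ref{tab:tori}, and its generators are regular. The maximal subgroups of
$S$ containing $T_0\cap S$ are those in the last column; see \cite[\S4]{We} and
\cite[Tab.~6]{GM12}.

\begin{table}[htb]
\caption{Maximal overgroups of cyclic tori}   \label{tab:tori}
$$\begin{array}{c|cc}
 S& |T_0|& \text{maximal overgroups}\\
\hline
 {}^3D_4(q)& q^4-q^2+1& T_0.4\\
 F_4(q),\ q>2& q^4-q^2+1& {}^3D_4(q).3\ \ (\text{long and short})\\
 E_6^\eps(q)& q^6+\eps q^3+1& \PSL_3^\eps(q^3).3\\
 E_7(q)& (q+1)(q^6-q^3+1)& (E_6T_1.2)^F
\end{array}$$
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:char2}]
We first choose an admissible element $z$, and $\omega\in Z(G)$ of order $d$,
with $F(\cC_z)=\omega\cC_z$.

In types $D_4$ and $E_7$ take $z=1$. In type $F_4$ take $z=\varpi_3^\vee(b)$,
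where the order of $b$ is whichever of $q\pm1$ is prime to~$3$. This order is at
least~$5$, so $C_G(z)=L$. Also $F(z)=z^{\pm1}$ is conjugate to $z$.

In type $E_6$, the coweight $\la=\varpi_3^\vee-\varpi_5^\vee$ takes only the
values $0,\pm1$ on roots. It is negated by the graph automorphism and has order
$3$ modulo the coroot lattice. Take $z=(3\la)(b)$ with $b$ of order
$d(q-\eps)$. Then $z=1$ or $C_G(z)=C_G(\la)$, so $z$ is admissible. Moreover
$F(z)=\omega z$, where $\omega=(3\la)(b^{\eps q-1})$ is central of order $d$.

Let $\hat H=\{g\in G\mid g^{-1}F(g)\in\langle\omega\rangle\}$. Then
$\hat H/Z(\hat H)=G_{\rm ad}^F$. Choose $s\in\hat H$ mapping to a generator of
$T_0$. Replacing $s$ by $s^{-1}$ if necessary, we have $F(s)=\omega s$. By
uniqueness, the closed orbit over $\chi(s)$ in Theorem~\ref{thm:pairs} is stable
under $(x,t)\mapsto(\omega^{-1}F(x),F(t))$. By Lang's theorem it contains a
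fixed pair. As $s$ is regular semisimple, $xt$ is conjugate to $s$, and we may
assume $xt=s$. Here $x\in\hat H$ and $t\in G^F$. Also $t\ne1$, since $\cC_z$
contains no regular elements.

We claim that $H=\langle x,t\rangle$ equals $\hat H$. If not, then $t$ and
$T_0\cap S$ lie in one of the subgroups in Table~\ref{tab:tori}.

In type $D_4$, the involution $t$ would invert $s$. Then $s$ lies in a dihedral
group generated by two root elements, and so in a root $\SL_2$. This is
impossible for a regular element.

In type $E_6$, an involution of $\PSL_3^\eps(q^3).3$ has non-trivial components
in all three factors of a subsystem subgroup $A_2^3$. On the $27$-dimensional
module its commutator space has dimension~$12$, while that of $t$ has
dimension~$6$.

In type $E_7$, an involution in $E_6T_1.2$ outside $E_6T_1$ has a
$28$-dimensional commutator space on $V$. So $t\in E_6T_1$. As $s$ has odd
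order, it lies in $E_6T_1$, and hence so does $x$. Both $x$ and $t$ are
unipotent, so $s\in E_6$. But $|T_0\cap E_6|=q^6-q^3+1<|s|$.

In type $F_4$, the orders of $x$ and $t$ are prime to~$3$. So $H$ lies in a
long or short subsystem subgroup $D_4$. In the short one, every non-trivial
unipotent class has a short root element in its closure, so this subgroup does
not contain $t$. Suppose $H$ lies in the long one. Then $t$ is a root element
of $D_4$, and $x$ centralises a Levi subgroup $A_2$ of $D_4$. On an
$8$-dimensional module, $t$ has a $6$-dimensional fixed space and $x$ has an
eigenspace of dimension at least~$3$. So $s$ and $x$ share an eigenvalue, which
is $1$ because their orders are coprime. The weights of this module are short
roots of $G$, so $s$ is not regular, a contradiction.

Thus $H=\hat H$. By Remark~\ref{rem:unique}, any triple with product~$1$ from
the $\hat H$-classes of $x$, $t$ and $s^{-1}$ is conjugate to $(x,t,s^{-1})$ by
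some $g\in G$. Then $g^{-1}F(g)$ centralises $H$, so the image of $g$ in
$G_{\rm ad}$ is $F$-fixed. Hence the triple is rigid in $\hat H$. By
Lemma~\ref{lem:rigid}, $G_{\rm ad}^F$ is the Galois group of a regular extension
of $\Qab(\tau)$.

If $d=1$ we are done. If $d=3$, the fixed field of $S$ is a cyclic cubic
extension of $\Qab(\tau)$. As $t\in S$, it is ramified at only two points, both
rational and totally ramified. So it is a rational function field over $\Qab$,
and $S$ is a regular Galois group over it. Finally, $\Qab$ is Hilbertian, so $S$
is a Galois group over $\Qab$.
\end{proof}

\end{document}
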